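\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lined,boxed,ruled,algo2e,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\hO}{\widehat O}
\newcommand{\LL}{\mathbf L}
\newcommand{\DD}{\mathbf D}
\newcommand{\EE}{\mathbf E}
\newcommand{\JJ}{\mathbf J}
\newcommand{\SM}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\SC}{\operatorname{SC}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\capa}{\operatorname{cap}}
\DontPrintSemicolon

\title{Fully Dynamic Commute Times on Eulerian Digraphs\\ in Subpolynomial Time against an Adaptive Adversary}
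\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that random-walk quantities of a fully dynamic directed graph can be maintained with no assumption on mixing, as long as the graph stays Eulerian.
On weighted Eulerian digraphs with $n$ vertices, our data structure returns $(1\pm\eps)$-approximate commute times and escape probabilities in $n^{o(1)}$ amortized time per query and per changed arc.
More generally, it returns an approximate Schur complement onto any query set $S$ in amortized time $|S|\,n^{o(1)}$.
The guarantees hold against an adaptive adversary, even one that sees all past random bits.

No sublinear bound was known for Eulerian digraphs.
In the special case of undirected graphs, the best published bound was $n^{2/3+o(1)}$, and it required an oblivious adversary.
\end{abstract}

\section{Introduction}

Commute times, escape probabilities and effective resistances link the random walk on a graph to its Laplacian.
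In a static graph, each of them can be approximated in nearly linear time with a Laplacian solver, whether the graph is undirected~\cite{ST04} or directed~\cite{CKP17,CKK18}.
The directed theory is built on \emph{Eulerian} graphs, in which every vertex has equal weighted in-degree and out-degree.
These graphs describe the Markov chains, reversible or not, whose stationary distribution is given explicitly.
They include all undirected graphs and all doubly stochastic chains.

Much less is known when the graph changes.
For undirected graphs, Durfee, Gao, Goranci and Peng~\cite{DGGP19} gave a data structure for $(1\pm\eps)$-approximate effective resistances with sublinear time per operation.
Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGH20} improved the time to $n^{2/3+o(1)}$.
Both results assume an oblivious adversary.
With only insertions or only deletions, total time $\widetilde O(n^2)$ is possible~\cite{GKP26}.
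For Eulerian digraphs one can maintain an edge sparsifier~\cite{Zha25} and run a solver on it, but a query then takes $\Omega(n)$ time.

Peng, Sachdeva, Yang and Zhao~\cite{PSYZ26}, building on~\cite{LS23}, recently obtained polylogarithmic time for graphs that mix rapidly.
They treat undirected expanders, as well as fast-mixing digraphs whose stationary distribution is nearly uniform.
They also prove that, under the OMv conjecture, approximating the stationary distribution of a general fast-mixing digraph takes time $n^{1/2-o(1)}$.
Their bound applies to commute times too: every cycle of their hard instance passes through one vertex $s$, so the commute time between $s$ and $v$ is the reciprocal of the stationary probability of $v$.
Some control on the stationary distribution is therefore needed.
This leaves open whether mixing is needed as well.

We show that when the stationary distribution is known, it is not.
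Theorem~\ref{thm:main} maintains commute times, escape probabilities and Schur complements of \emph{every} Eulerian digraph with polynomially bounded weights in $n^{o(1)}$ amortized time.
An update may be any set of arc insertions and deletions that keeps the graph Eulerian.
Examples are inserting an undirected edge, deleting a directed cycle, and exchanging the heads of two arcs of equal weight.
The data structure works against an adaptive adversary, so it can be used inside algorithms that act on its answers.

Our bound is randomized and amortized, and on expanders the polylogarithmic bounds of~\cite{PSYZ26} are faster.
We do not cover their non-Eulerian graphs.
We allow any $\eps\ge 2^{-\log^{0.01}n}$.
Some lower limit on $\eps$ is unavoidable under OMv, since inverse polynomial accuracy is hard already on undirected graphs~\cite{GHP18}.

\subsection{Overview}

We follow the vertex sparsifier framework of~\cite{DGGP19,CGH20}.
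A graph with $m$ arcs is replaced by an approximate Schur complement onto about $m/k$ terminals, and the construction is repeated on the result.
Before an arc is updated, its endpoints are made terminals.
The Schur complement is represented by walks, which are cut into \emph{pieces} at the terminals.
One new terminal changes $\poly(k)$ pieces, and passing these changes on would cancel the gain in size.
The whole problem is to pass on only $k^{o(1)}$ changes.
On a digraph there is a further constraint.
The maintained graph must be \emph{exactly} Eulerian, and its flows must be accurate on large scales, because a small drift around a long cycle changes the walk completely.
The solution has four parts.

First, we build one family of walks that is accurate for all admissible terminal sets at once (Section~\ref{sec:walks}).
The terminals may then depend on the walks.
We eliminate vertices by repeated partial squaring~\cite{KLP16,PS22} and concatenate walks along expanders, as in derandomized squaring~\cite{RV05,AKM20,KMP22}.
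An expander does not depend on where the walks will later be cut.
A static algorithm discards the self-loops that elimination creates, but we cannot, because a future terminal may lie on one.
We use hitting probabilities to set most loops aside, at the price of $O(\log n)$ extra terminals for each new one.

Second, we embed the pieces along short paths in a small \emph{backbone} graph that seldom changes (Section~\ref{sec:backbone}).
The backbone is a greedy spanner in the style of~\cite{BSS22,CKL24,KMZ24}, and each of its edges is certified by a bundle of spanners as in~\cite{ADK16}.
A piece that has been cut only a few times still serves as a certificate.
By adding a few random terminals of our own, we make sure that almost all pieces stay in this state, whatever the adversary does.

Third, we sample the pieces (Section~\ref{sec:sample}).
A batch of pieces may touch many terminals, so we first slide their ends along the backbone to the few places where the batch is concentrated.
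We then sample inside expanders~\cite{CKP17,BBP22} and repair the degrees with stars~\cite{Zha25}.
Robustness to the adversary rests on the fact that deleting a row and a column cannot increase the norm of an error matrix, which is also used in~\cite{PYZ26}.

Fourth, the flow that repairs the degrees still changes slightly whenever a piece is cut (Section~\ref{sec:lazy}).
These changes are sums of short cycles, and a short cycle of small weight is spectrally negligible, so we postpone them.
When an edge is overloaded or disappears, we toggle short cycles~\cite{CGP18} to move the postponed flow off that edge, and report only a sparse remainder.
Batching in time, as in~\cite{CKL22}, keeps the postponed cycles short.

\section{Preliminaries}

Throughout, $n$ is the number of vertices of the input graph and exceeds a large constant.
Logarithms are to base two.
All graphs and operation sequences have size $\poly(n)$, and \emph{with high probability} means with probability $1-n^{-C}$ for any desired constant $C$.
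We fix $\eps\in[2^{-\log^{0.01}n},1/2]$ and set
\[
k=2^{\lceil\log^{0.965}n\rceil},\qquad \lambda=\text{the largest power of $1/2$ that is at most }\eps/\log^3n .
\]
The notation $\hO(\cdot)$ hides factors $2^{O(\log^{0.93}n)}$.
The letter $K$ denotes a quantity $2^{O(\log^{0.98}n)}$, where the constant may change from line to line.
Thus $1/\lambda=\hO(1)$, $\hO(1)=k^{o(1)}$ and $\poly(k)\le K=n^{o(1)}$.

Let $G$ be a weighted directed multigraph.
For vectors $x,y$ on its vertices write $\ell_{ab}=x_a(y_a-y_b)$.
The Laplacian and the energy of $G$ are defined by sums over its arcs:
\[
x^\top\LL_Gy=\sum_{(a,b)}w_{ab}\,\ell_{ab},\qquad \cE_G(x)=\frac12\sum_{(a,b)}w_{ab}(x_a-x_b)^2 .
\]
Loops contribute nothing and are ignored.
The graph is Eulerian exactly when $\one^\top\LL_G=0$, and then $x^\top\LL_Gx=\cE_G(x)$.
An undirected edge is a pair of opposite arcs.
Replacing a walk $v_0,\dots,v_r$ by a single arc changes the Laplacian by
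\begin{equation}\label{eq:shortcut}
\ell_{v_0v_r}-\sum_{i=1}^r\ell_{v_{i-1}v_i}=\sum_{i<j}(x_{v_{i-1}}-x_{v_i})(y_{v_{j-1}}-y_{v_j}).
\end{equation}

\begin{definition}[Approximation~\cite{CKP17}]
For Eulerian Laplacians, $\widetilde\LL\approx_\eps\LL$ means that
$|x^\top(\widetilde\LL-\LL)y|\le\eps\sqrt{x^\top\LL x\cdot y^\top\LL y}$ for all $x,y$.
We use the same notation for the graphs.
\end{definition}

Let $\LL$ be Eulerian and let $T$ be a set of vertices.
Every $y\in\mathbb R^T$ has an extension $\hat y$ such that $\LL\hat y$ vanishes outside $T$.
The Schur complement is given by $\SC(\LL,T)y=(\LL\hat y)_T$ for any such extension.
We use the following standard properties.
The Schur complement is again an Eulerian Laplacian, it commutes with transposition, and it can be taken in stages.
Adding to $\LL$ a matrix supported on $T\times T$ adds the same matrix to $\SC(\LL,T)$.
If $G$ is undirected, then $x^\top\SC(G,T)x$ is the least energy of an extension of $x$.

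\begin{fact}[Capacities and commute times]\label{fact:cap}
Let $G$ be Eulerian, let $\deg(v)$ be the weighted out-degree of $v$, and let $v\notin Z$.
The $(v,v)$ entry of $\SC(G,Z\cup\{v\})$ is
\[
\capa(v,Z)=\deg(v)\cdot\Pr[\text{the walk from $v$ meets $Z$ before it returns to $v$}].
\]
If $G$ is connected, the commute time between $u$ and $v$ is $\sum_a\deg(a)/\capa(v,\{u\})$~\cite[Chapter~2]{AF02}.
If $G$ is undirected, their effective resistance is $1/\capa(v,\{u\})$.
\end{fact}

\begin{lemma}[Stability]\label{lem:stable}
If $\widetilde\LL\approx_\alpha\LL$ with $\alpha\le1/10$, then $\SC(\widetilde\LL,T)\approx_{2\alpha}\SC(\LL,T)$.
A chain of approximations whose errors sum to $\alpha\le1/2$ is an approximation with error $2\alpha$.
\end{lemma}
\begin{proof}
Let $\SM$ and $\widetilde\SM$ be the two Schur complements.
Extend $x$ and $y$ so that $\LL^\top\hat x$ and $\widetilde\LL\hat y$ vanish outside $T$. Then
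\[
|x^\top(\widetilde\SM-\SM)y|=|\hat x^\top(\widetilde\LL-\LL)\hat y|\le\alpha(1-\alpha)^{-1/2}\sqrt{x^\top\SM x\cdot y^\top\widetilde\SM y}.
\]
Taking $x=y$ gives $y^\top\widetilde\SM y\le2y^\top\SM y$, and the first claim follows.
Along a chain, the quadratic form grows by a factor of at most $e^\alpha\le2$, so the second claim is the triangle inequality.
\end{proof}

We use two dynamic algorithms from the literature.

\begin{theorem}[Dynamic shortest paths~\cite{KMP24}]\label{thm:apsp}
There is a deterministic data structure for unweighted undirected graphs of size $\poly(n)$ under edge insertions and deletions that estimates distances within a factor $2^{O(\log^{6/7}n\log\log n)}$.
It takes time $2^{O(\log^{20/21}n\log\log n)}$ per initial vertex or edge, per update and per query.
It reports a path with the same approximation guarantee in $O(\log n)$ time per edge.
\end{theorem}

Accordingly, we fix a power of two $h=2^{O(\log^{6/7}n\log\log n)}$ with the following property.
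A \emph{search} between two vertices of an $N$-vertex graph either returns a simple path with at most $h$ edges or fails, and it fails only if their distance exceeds $2\log N+2$.
A multigraph with $N$ vertices and $2N$ edges has a cycle of length at most $2\log N+2$.
Hence \emph{a graph that receives an edge only after a failed search between its ends always has fewer than $2N$ edges}.

\begin{theorem}[Expander decomposition and pruning~\cite{SW19}]\label{thm:exp}
There is $\phi=1/\poly(\log n)$ for which the following holds.
With high probability and in time $\poly(\log n)$ per edge, the edges of an unweighted multigraph can be partitioned into subgraphs of conductance at least $\phi$, such that each vertex lies in $O(\log n)$ of them.
When one such subgraph undergoes edge deletions, a growing set of pruned vertices can be maintained deterministically in amortized time $\poly(\log n)$ per deletion.
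After $i$ deletions this set has volume $O(i/\phi)$, and with respect to the current edges and degrees, for all $x$,
\[
\min_{z\in\mathbb R}\sum_{a\text{ not pruned}}\deg(a)(x_a-z)^2\le O(\phi^{-2})\sum_{\{a,b\}}(x_a-x_b)^2 .
\]
\end{theorem}

The partition comes from applying the decomposition of~\cite{SW19} repeatedly to the edges between clusters.
The inequality is Cheeger's inequality for the unpruned part.
Once a $\phi/10$ fraction of the edges has been deleted, we regard every vertex as pruned.

\section{Fully Dynamic Commute Times on Eulerian Graphs}

\begin{theorem}[Dynamic Eulerian Schur complements]\label{thm:main}
Let $G$ be an Eulerian graph with $n$ vertices, initially $m$ arcs, and positive integer weights bounded by $\poly(n)$.
Let $2^{-\log^{0.01}n}\le\eps\le1/2$.
For some $K=2^{O(\log^{0.98}n)}$, there is a data structure with preprocessing time $(m+n)K$ that supports the following operations.
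\begin{itemize}
\item \textsc{Update}: insert and delete a total of $s$ arcs so that $G$ stays Eulerian, in amortized time $sK$.
\item \textsc{Query}$(S)$: return an Eulerian graph $H$ with at most $|S|K$ arcs and $\SC(H,S)\approx_\eps\SC(G,S)$, in amortized time $|S|K$.
\end{itemize}
In particular, for any two vertices it returns in amortized time $K$ a $(1\pm\eps)$-approximation of the escape probability, of the commute time if $G$ is connected, and of the effective resistance if $G$ is undirected.
All guarantees hold with high probability over $\poly(n)$ operations chosen by an adversary that sees all past random bits.
\end{theorem}

The theorem follows by stacking copies of a data structure that shrinks the graph by a factor close to $k$.
We state that data structure here and construct it in Sections~\ref{sec:walks} and~\ref{sec:recourse}.
The \emph{size} of an operation is the number of arcs or terminals it involves.

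\begin{theorem}[One level]\label{thm:level}
There is $\gamma=\hO(1)$ for which the following holds.
Let $G$ be an Eulerian graph with at most $m$ arcs, where $m\ge k^2$, and with integer weights of at most $\log^3n$ bits.
There is a data structure that accepts updates and terminal additions of total size at most $m/(\gamma k)$ and maintains an Eulerian graph $\widetilde H$.
With high probability against the adversary of Theorem~\ref{thm:main}:
\begin{enumerate}
\item after each operation, $\SC(\widetilde H,S)\approx_{O(\lambda\log n)}\SC(G,S)$ for every set $S$ of added terminals;
\item $\widetilde H$ undergoes at most $\gamma m/k$ arc insertions and deletions in total, counting its initial arcs;
\item the total time, including preprocessing, is $mK$.
\end{enumerate}
The weights of $\widetilde H$ are multiples of $2^{-O(\log^2n)}$ and are at most $\poly(n)$ times the largest input weight.
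\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let $G_0=G$, $m_0=\max\{2|E(G)|,k^2\}$ and $m_{i+1}=\gamma m_i/k$.
Let $D=O(\log^{0.035}n)$ be the first index with $m_D<k^2$.
For $i<D$, level $i$ runs Theorem~\ref{thm:level} on $G_i$ with parameter $m_i$, and $G_{i+1}$ is its output.
So $G_i$ has at most $m_i$ arcs.
Each level adds $O(\log^2n)$ bits to the weights, so after scaling they always have at most $\log^3n$ bits.

The changes that one operation causes in $G_{i+1}$ form one update of level $i+1$.
If an operation would exceed the budget $m_i/(\gamma k)$ of level $i$, we restart levels $i,\dots,D-1$.
An update is applied to $G_i$ before the restart, and terminals are added after it.
A restart of level $0$ also resets $m_0$.

For a query, start with $i=0$.
While $i<D$ and $|S|\le m_i/(\gamma k)$, add $S$ to the terminals of level $i$, pass the resulting updates down, and increase $i$.
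Then return $G_i$, which has at most $\max\{k^2,\gamma k|S|\}$ arcs.
By Lemma~\ref{lem:stable} the error is $O(D\lambda\log n)\le\eps/2$.
When $|S|=2$, we compute $\SC(G_i,S)$ by Gaussian elimination and apply Fact~\ref{fact:cap}.

During one run of level $i$, level $i+1$ receives operations of total size at most $2m_{i+1}$, so it is started $O(\gamma k)$ times.
The time spent during one run of level $0$ is therefore
\[
\sum_{i<D}O(\gamma k)^i\,m_iK\le D\cdot O(\gamma^2)^D\,m_0K=m_0K,
\]
because $O(\gamma^2)^D=2^{O(\log^{0.965}n)}$.
The first run is charged to preprocessing.
A run of level $0$ ends only after operations of total size $s>m_0/(\gamma k)$, counting the one that ends it.
The next run has parameter at most $m_0+2s=O(\gamma ks)$, and we charge it to these operations.
A union bound over all runs completes the proof.
\end{proof}

\section{One Family of Walks for All Terminal Sets}\label{sec:walks}

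Let $\cP$ be a family of weighted directed walks and let $T$ be a set of terminals.
Cutting each walk at all its visits to $T$ divides it into \emph{pieces}.
The graph $\cP[T]$ has one arc for each piece, from its first to its last vertex, with the weight of the walk.

Suppose that the walks traverse each arc of $G$ with total weight equal to the weight of that arc.
Then an arc with both ends in $T$ appears in $\cP[T]$, with its full weight, as a set of one-step pieces.
We call an Eulerian graph $G'$ a \emph{$T$-modification} of $G$ if it arises by inserting and deleting arcs with both ends in $T$.
Here $T$ may contain new vertices.
We write $\cP[T]+G'-G$ for the Eulerian graph obtained by making the same changes in $\cP[T]$.

\begin{theorem}[Walk system]\label{thm:walks}
Let $G=(V,E)$ be as in Theorem~\ref{thm:level}, without isolated vertices.
With high probability, in time $mK$ we can compute
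\begin{itemize}
\item a family $\cP$ of at most $mK$ walks in $G$, each of length at most $K$, whose weights are multiples of $2^{-O(\log^2n)}$;
\item a set $T_0$ of $O(m/k)$ vertices;
\item an acyclic graph of \emph{pointers} on $V$, in which each vertex reaches $O(\log n)$ vertices and no pointer starts in $T_0$.
\end{itemize}
Call $T$ \emph{admissible} if $T_0\subseteq T$ and no pointer leaves $T$. Then:
\begin{enumerate}
\item the walks traverse each arc with total weight equal to its weight in $G$;
\item each walk either has both ends in $T_0$, or is a closed walk at a vertex that all its vertices reach along pointers;
\item $\cP[T]+G'-G\approx_{\lambda\log n}\SC(G',T)$ for every admissible $T$ and every $T$-modification $G'$.
\end{enumerate}
\end{theorem}

\subsection{Sparse Couplings}

Eliminating a vertex exactly would join every incoming walk to every outgoing walk.
The next lemma gives a sparse substitute with the same marginals.
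It is a variant of the weighted expanders of~\cite{KLP16,KMP22}.
Write $\|x\|_\alpha^2=\sum_i\alpha_ix_i^2$.

\begin{lemma}[Coupling]\label{lem:coupling}
Let $\alpha_1,\dots,\alpha_p$ and $\beta_1,\dots,\beta_{p'}$ be positive integers with the same sum $d$, and let $I\subseteq[p]$ and $I'\subseteq[p']$.
There is a nonnegative matrix $\pi$ with row sums $\alpha$, column sums $\beta$ and $(p+p')\lambda^{-O(1)}$ nonzero entries, all multiples of $2^{-O(\log n)}$, such that
\begin{enumerate}
\item $|x^\top(\pi-\alpha\beta^\top/d)y|\le\lambda\|x\|_\alpha\|y\|_\beta$ for all $x,y$;
\item $\pi(i,I')\le\alpha_i(\beta(I')/d+\lambda^2)$ and $\pi(I,j)\le\beta_j(\alpha(I)/d+\lambda^2)$ for all $i,j$.
\end{enumerate}
It can be computed with $(p+p')\lambda^{-O(1)}$ arithmetic operations.
\end{lemma}
\begin{proof}
Let $N=\Theta(p+p')$ be a perfect square with $N\ge p,p'$.
The alias method~\cite{Wal77} writes $\alpha=\sum_{s=1}^N\alpha^s$, where each $\alpha^s\ge0$ has sum $d/N$ and at most two nonzero entries.
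Decompose $\beta$ in the same way.
Let $X$ be the transition matrix of a regular expander on $N$ vertices with degree $\lambda^{-O(1)}$ and $\|X-\one\one^\top/N\|\le\lambda/2$, for example a power of a Margulis--Gabber--Galil graph~\cite{GG81}.
Set
\[
\pi=\frac Nd\sum_{s,s'}X_{ss'}\,\alpha^s(\beta^{s'})^\top .
\]
This matrix has the required marginals and sparsity, and replacing $X$ by $\one\one^\top/N$ gives $\alpha\beta^\top/d$.
By Cauchy--Schwarz, $\sum_s\langle\alpha^s,x\rangle^2\le\frac dN\|x\|_\alpha^2$, and likewise for $\beta$.
So (1) holds with $\lambda/2$.
This construction does not use integrality.

The sets $I$ and $I'$ divide $\alpha\beta^\top/d$ into four blocks, each of which is the product coupling of its own marginals.
Apply the construction to each block separately.
Then (2) holds with equality and without the term $\lambda^2$.
By Cauchy--Schwarz over the blocks, (1) still holds with $\lambda/2$.

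Finally, round the entries down to multiples of $2^{-O(\log n)}$, losing total mass at most $\lambda^2/4$, and restore the marginals greedily with at most $p+p'$ further entries.
The entries change by at most $\lambda^2/2$ in total.
Since all $\alpha_i,\beta_j\ge1$, both claims follow.
\end{proof}

\subsection{Elimination with Parked Loops}

The construction keeps a set $A$ of \emph{active} vertices.
Each walk is either \emph{free} or \emph{parked}.
A free walk has both ends in $A$.
A parked walk is closed and is never changed again.
To \emph{concatenate} two free walks with weight $w$, we subtract $w$ from the weight of each and add their concatenation as a free walk of weight $w$.
This preserves the total weight on every arc.
It also preserves the property that the free walks starting at $v$ and those ending at $v$ have the same total weight, which we call $d_v$.

Each round eliminates a set $F\subseteq A$.
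Let $\zeta$ be the least number such that, for every $v\in F$, the free walks from $v$ to $F$ and the free walks from $F$ to $v$ each have weight at most $\zeta d_v$.
We use two procedures, each of which acts at all $v\in F$ simultaneously.
\begin{itemize}
\item $\textsc{Join}(\tau)$.
Let $\alpha$ and $\beta$ be the weights of the free walks ending and starting at $v$.
Let $I$ and $I'$ index those whose other end is in $F$.
Apply Lemma~\ref{lem:coupling}, in units of the current common denominator, and concatenate walks $i$ and $j$ with weight $\tau\pi_{ij}$.
This is always possible for $\tau=1/2$.
It is possible for $\tau=1$ if no free walk has both ends in $F$.
\item $\textsc{Absorb}$, which requires $\zeta\le\lambda^2/2$.
Greedily concatenate walks from $A\setminus F$ to $v$ with walks from $v$ to $F$ until the latter are used up.
Use at most a $\lambda^2$ fraction of each of the former.
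Afterwards no free walk has both ends in $F$.
\end{itemize}
Set $R=32\log k$ and $\eta=1/(8R)$.
The construction is Algorithm~\ref{alg:walks}.
At the start of each round, no free walk has an active vertex in its interior.

\begin{algorithm2e}[t]
\caption{Building the walk system}\label{alg:walks}
$\cP\gets$ the arcs of $G$, as free walks; \ $A\gets V$\;
$Z\gets$ the vertices with more than $k$ outgoing arcs, and a random sample of $V$ at rate $1/k$\;
\For{$r=1,\dots,R$}{
  \For{$u\in V\setminus A$}{
    For all $v\in A$, estimate within $\eta/2$ the probability $p_u(v)$ that the random walk in $G$ from $u$ first meets $A$ at $v$\;
    Add a pointer $u\to v$ if the estimate is at least $1-3\eta/2$\;
  }
  For each $v\in A$, park every free closed walk at $v$ all of whose vertices reach $v$ along pointers\;
  Choose $F\subseteq A\setminus Z$ with $|F|\ge|A\setminus Z|/32$ such that, for each $v\in F$, at most half of the weight of the nonclosed free walks starting at $v$ ends in $F$, and at most half of the weight of those ending at $v$ starts in $F$\;
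  \lWhile{$\zeta>\lambda^2/2$}{$\textsc{Join}(1/2)$}
  $\textsc{Absorb}$; \ $\textsc{Join}(1)$; \ $A\gets A\setminus F$\;
}
$T_0\gets A$\;
\end{algorithm2e}

Call a set $T$ \emph{compatible} if every parked walk that meets $T$ is parked at a vertex of $T$.
A set that is compatible at some time was compatible at all earlier times.

\begin{lemma}[One step]\label{lem:step}
Let $T$ be compatible and let $G'$ be a $T$-modification of $G$.
A call to \textsc{Join} or \textsc{Absorb} replaces $\SC(\cP[T]+G'-G,T)$ by a $4\lambda$-approximation of it.
\end{lemma}
\begin{proof}
Let $\LL$ and $\LL''$ be the Laplacians of $\cP[T]+G'-G$ before and after the call.
A concatenation at a vertex of $T$ does not change the pieces.
Consider $v\in F\setminus T$.
Let $(a_i,v)$ be the last piece of the $i$th free walk ending at $v$, and let $(v,b_j)$ be the first piece of the $j$th free walk starting at $v$.
Walks parked at $v$ avoid $T$ and give only loops, so these pieces are all the arcs at $v$.
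By~\eqref{eq:shortcut}, concatenating $i$ and $j$ with weight $w$ adds $w(x_{a_i}-x_v)(y_v-y_{b_j})$ to $x^\top\LL y$.

For \textsc{Absorb}, Cauchy--Schwarz bounds the sum of these terms by $\sqrt{2\lambda^2x^\top\LL x\cdot2y^\top\LL y}$.
So $\LL''\approx_{2\lambda}\LL$, and Lemma~\ref{lem:stable} applies.

For \textsc{Join}, let $\LL'$ be the Laplacian we would get from the product couplings $\alpha\beta^\top/d_v$. Then
\[
x^\top\LL'y=x^\top\LL y-\tau\sum_{v\in F\setminus T}\frac{(\LL^\top x)_v(\LL y)_v}{d_v},
\]
where vertices with $d_v=0$ are omitted.
If $\LL y$ vanishes outside $T$, then $\LL'y=\LL y$.
Hence $\SC(\LL',T)=\SC(\LL,T)$.

The matrix $\pi-\alpha\beta^\top/d_v$ has zero row and column sums.
In the contribution of $v$ to $x^\top(\LL''-\LL')y$, we may therefore replace $x_v$ by the $\alpha$-mean $\bar x$ of the $x_{a_i}$, and $y_v$ by the $\beta$-mean $\bar y$ of the $y_{b_j}$.
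By Lemma~\ref{lem:coupling}, the absolute value of this contribution is at most
\[
\tau\lambda\Big(\sum_i\alpha_i(x_{a_i}-\bar x)^2\Big)^{1/2}\Big(\sum_j\beta_j(y_{b_j}-\bar y)^2\Big)^{1/2}.
\]
The first sum is at most $\sum_{i,j}\frac{\alpha_i\beta_j}{d_v}(x_{a_i}-x_{b_j})^2$, and the same holds for $y$.
The graph of $\LL'$ contains the arcs $(a_i,b_j)$ with weights $\tau\alpha_i\beta_j/d_v$, separately for each $v$.
They are not one-step pieces, so the modification does not delete them.
Cauchy--Schwarz over $v$ gives $\LL''\approx_{2\lambda}\LL'$, and Lemma~\ref{lem:stable} applies again.
\end{proof}

Squaring makes little progress at a vertex whose free walks are almost all closed.
Parking prevents this.

\begin{lemma}[Rounds are short]\label{lem:round}
If all estimates are accurate, then each round makes $O(\log\log n)$ calls to \textsc{Join}.
\end{lemma}
\begin{proof}
By induction, the earlier rounds made $O(R\log\log n)=o(\log n)$ calls.
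By Lemmas~\ref{lem:step} and~\ref{lem:stable}, after the parking step we have $\cP[T]\approx_{1/3}\SC(G,T)$ for every compatible $T\supseteq A$.
Fix $v\in A$, and let $d'_v$ be the weight of the nonclosed free walks starting at $v$.
This is also the weight of those ending at $v$.
We claim that $d'_v\ge\eta d_v/2$.

Let $C$ be the set of vertices that reach $v$ along pointers, including $v$.
Active vertices have no outgoing pointers, so $C\cap A=\{v\}$ and $A$ is compatible.
A walk parked at a vertex of $C\setminus\{v\}$ lies inside $C\setminus\{v\}$, so $(V\setminus C)\cup\{v\}$ is compatible too.
Every free walk starting at $v$ leaves $C$ before it returns to $v$, since otherwise it would have been parked.
Comparing the $(v,v)$ entries for these two terminal sets gives
\[
d'_v\ge\tfrac23\capa(v,A\setminus\{v\}),\qquad d_v\le\tfrac43\capa(v,V\setminus C).
\]
A vertex $u\notin C$ either is active or received no pointer to $v$, so $p_u(v)\le1-\eta$.
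By the strong Markov property, $\capa(v,A\setminus\{v\})\ge\eta\capa(v,V\setminus C)$.
This proves the claim.

By the choice of $F$, we start with $\zeta\le1-\eta/4$.
A call to $\textsc{Join}(1/2)$ halves $d_v$ for each $v\in F$ and uses up all free walks from $F$ to $F$.
Each new walk from $F$ to $F$ is a concatenation of two old ones.
By part (2) of Lemma~\ref{lem:coupling}, the new value of $\zeta$ is at most $\zeta(\zeta+\lambda^2)$.
For $\lambda^2/2\le\zeta\le1-\eta/4$ this is at most $\zeta^{3/2}$.
So $O(\log(\eta^{-1}\log\lambda^{-1}))=O(\log\log n)$ calls suffice.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:walks}}

\begin{proof}
Properties (1) and (2) hold by construction.
An admissible set is compatible and contains the ends of all free walks.
There are $O(R\log\log n)=o(\log n)$ calls in total, so (3) follows from Lemmas~\ref{lem:step} and~\ref{lem:stable}.
Each call multiplies the number of walks by $\lambda^{-O(1)}$, at most doubles their length, and adds $O(\log n)$ bits to the denominator.
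This gives the bounds on $\cP$, since $R\log\log n\cdot\log(1/\lambda)=O(\log^{0.98}n)$.
Also, $|T_0|\le|Z|+(31/32)^R|V|=O(m/k)$ with high probability.

Consider a path of pointers $u_0\to u_1\to\dots\to u_s$.
A pointer is created when its head is active and its tail is not.
So the rounds in which these pointers were created strictly increase along the path, and the pointer graph is acyclic.
Let $A$ be the active set in the round of the last pointer.
By the strong Markov property, the walk from $u_0$ first meets $A$ at $u_s$ with probability at least $(1-2\eta)^R\ge3/4$.
For each round, at most one vertex has this property.
Hence $u_0$ reaches at most $R$ other vertices.

To find $F$, sample $A\setminus Z$ at rate $1/8$ and keep the vertices that satisfy both conditions with respect to the whole sample.
By Markov's inequality a sampled vertex is kept with probability at least $1/2$.
So $O(\log n)$ trials produce a large enough set with high probability.

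To estimate $p_u$, we simulate $O(\eta^{-2}\log n)$ walks from $u$.
As in~\cite{DGGP19}, we generate only the sequence of first visits: the distribution of the next new vertex is found by Gaussian elimination on the vertices visited so far.
We abandon a walk when it has seen its whole component or $\Theta(k\log n)$ distinct vertices.
A walk visits that many vertices without meeting $Z$ with probability $n^{-C}$ over the walk and $Z$, for a constant $C$ of our choice.
Since $Z\subseteq A$ at all times, Markov's inequality shows that with high probability over $Z$, abandoning walks changes every $p_u(v)$ in every round by at most $1/n$.
Vertices outside $A$ have at most $k$ outgoing arcs, so one simulation takes time $\poly(k\log n)\le K$.
\end{proof}

\section{Sparsifying the Pieces with Low Recourse}\label{sec:recourse}

We now prove Theorem~\ref{thm:level}.
Subdivide each arc of $G$ by a midpoint into two \emph{half-arcs} of the same weight.
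This does not change Schur complements onto original vertices.
Apply Theorem~\ref{thm:walks} to the subdivided graph, let $V$ be its vertex set, and start with $T=T_0$.
Whenever a vertex is made a terminal, we first add the vertices it reaches along pointers, one at a time, so that $T$ is always admissible.

To insert an arc, we make its ends terminals and copy the arc to $\widetilde H$, where it stays until it is deleted.
To delete an original arc, we make its ends and its midpoint terminals, and then delete the one-step pieces on its two half-arcs.
The execution thus consists of \emph{steps}: the initialization, the addition of a terminal, or the deletion of a half-arc.
During a step the data structure may add more terminals of its own.

Write the weights of the walks in binary.
This splits $\cP$ into $O(\log^3n)$ \emph{classes}, each consisting of walks of one weight.
The classes share the set $T$ and are otherwise handled separately.
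Until the final assembly we fix one class, scale its weight to $1$, and let $H$ be the graph of its current pieces.
This graph need not be Eulerian.
By Theorem~\ref{thm:walks}(2), every piece that is not a loop has both ends in $T$.

Set $q=\lceil m/k\rceil$ and $\sigma=h^2\log^{10}n$.
We allow at most $q/\sigma$ steps, which suffices if $\gamma$ is large enough.
Let $Q=\Theta(q\log^7n)$ be a power of two; it will bound $|T|$.
The pieces that ever exist form a laminar family, so there are at most $M=mK$ of them.
We take $M\ge Q$ to be a power of two.

\subsection{A Stable Backbone}\label{sec:backbone}

Loops need no representation until they are cut.
The one-step pieces on a half-arc all appear together, and we merge them into one \emph{explicit arc}, whose weight is their number.
Each such half-arc has a terminal as its midpoint, so there are at most $2|T|$ of them.

Every other piece enters the first of a sequence of \emph{tiers}.
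A tier either \emph{places} the piece or \emph{passes} it to the next tier.
Tier $j\ge0$ has parameters
\[
M_j=M/2^j,\qquad t_j=M_j/(32hQ),\qquad \theta_j=\lceil 2c_0M_j\log n/q\rceil,
\]
where $c_0$ is a large constant, and it exists if $t_j\ge1$.
A piece that gets beyond all tiers becomes an explicit arc of weight $1$.
Pieces enter tiers one at a time.
When a piece is cut, it stops being placed, explicit or waiting, and the new pieces start from the beginning.

We remember a piece even after it has been cut.
It is \emph{dead} once one of its half-arcs is deleted or more than $\sigma$ distinct vertices in its interior are terminals.
Until then it is \emph{alive}.

Tier $j$ keeps the following undirected graphs on the terminals, each with the data structure of Theorem~\ref{thm:apsp}.
\begin{itemize}
\item There are $t_j$ \emph{reserve graphs}. Their edges are pieces, and an edge is removed when its piece dies.
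\item There is a \emph{backbone}. Each backbone edge has a \emph{certificate}, which consists of $t_j$ paths of pieces between its ends.
The edge dies when at least half of these paths contain a dead piece.
The placed pieces whose paths use it are then passed to the next tier.
The edge is \emph{full} once $32h^2t_j$ pieces in total have been given a path through it.
Searches use only the backbone edges that are neither dead nor full.
\end{itemize}
The tier also keeps a counter $\mu_j(u)$ for each $u\in V$, initially zero.
Let $p_i=\min\{1,2^iq/|V|\}$.
At initialization the tier \emph{requests} each vertex with probability $p_0$.
Requested vertices are always made terminals before the next piece enters any tier.
Algorithm~\ref{alg:tier} describes an entry.

\begin{algorithm2e}[t]
\caption{A piece $P$ from $a$ to $b$ enters tier $j$}\label{alg:tier}
\For{each distinct vertex $u$ in the interior of $P$}{
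  Increase $\mu_j(u)$ by one; if now $\mu_j(u)=i\theta_j$ for an integer $i$, request $u$ with probability $p_i$\;
}
\uIf{the search between $a$ and $b$ in the backbone succeeds}{Place $P$ and give it the path found\;}
\uElseIf{the search between $a$ and $b$ fails in some reserve graph}{Add $P$ to one such reserve graph, and pass $P$ to the next tier\;}
\Else{
  Remove the $t_j$ paths found from the reserve graphs\;
  Create a backbone edge $\{a,b\}$ with these paths as its certificate\;
  Place $P$ and give it this edge as its path\;
}
\end{algorithm2e}

The requests ensure that no vertex can damage many pieces.

\begin{lemma}[Cumulative congestion]\label{lem:load}
With high probability, as long as at most $M_j$ pieces have entered tier $j$, the tier has made $O(q\log n)$ requests and $\mu_j(u)=O(M_j\log^2n/q)$ for every $u$.
\end{lemma}
\begin{proof}
Let $U_i=\{u:\mu_j(u)\ge i\theta_j\}$.
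A vertex is requested with probability $p_i$, by a fresh coin, when it joins $U_i$.
The walks of $\cP$ have $\poly(n)$ subwalks.
So with high probability the following holds for every subwalk and every $i$: if more than $c_0\log n/p_i$ of its interior vertices have joined $U_i$, then one of them has been requested.

An entering piece has no terminal in its interior.
It therefore has at most $c_0\log n/p_i$ interior vertices in $U_i$, and none if $p_i=1$.
A vertex of $U_{i+1}$ had its counter increased $\theta_j$ times while it was in $U_i$. Hence
\[
|U_{i+1}|\le\frac{M_jc_0\log n}{p_i\theta_j}\le\frac q{2p_i}\le\frac q{p_{i+1}},
\]
and $U_{i+1}=\emptyset$ once $p_i=1$, which happens for some $i=O(\log n)$.
This bounds the counters.
Since also $p_0|U_0|\le q$, a Chernoff bound gives $O(q)$ requests for each $i$.
\end{proof}

\begin{lemma}[Backbone]\label{lem:backbone}
With high probability, $|T|\le Q$ throughout, and $O(hQ)$ explicit arcs are ever created.
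At most $M_j$ pieces enter tier $j$, and it creates at most $4Q$ backbone edges.
After each step, its living backbone edges satisfy, for all $x$,
\begin{equation}\label{eq:backbone}
\sum_{\{a,b\}}t_j(x_a-x_b)^2\le\hO(1)\,\cE_H(x).
\end{equation}
The total time is $mK$.
\end{lemma}
\begin{proof}
Stop the algorithm just before $|T|$ exceeds $Q$ or, in any class, more than $M_j$ pieces enter a tier $j$.
We show that it is never stopped.
There are $O(\log^4n)$ tiers over all classes, and each added vertex brings $O(\log n)$ others.
By Lemma~\ref{lem:load}, all steps and requests together call for $O(q\log^6n)<Q$ terminals.

Fix a tier $j$.
A piece that enters it has at least two half-arcs.
If the piece contains a deleted half-arc, then an end of that half-arc lies in its interior.
So the number of dead pieces among those that entered the tier is at most
\[
\Big(\frac Q\sigma+\frac{2q}\sigma\Big)\max_u\mu_j(u)\le\frac{M_j}{512h^2}.
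\]
Each piece lies on at most one certificate path of the tier.
Hence at most $\frac2{t_j}\cdot\frac{M_j}{512h^2}=\frac Q{8h}$ backbone edges die.
A full edge lies on $32h^2t_j=hM_j/Q$ paths, so at most $Q$ edges become full.
Fewer than $2Q$ edges are neither dead nor full, because edges are created only after failed searches.
This gives at most $4Q$ backbone edges.

The deaths of backbone edges pass on at most $\frac Q{8h}\cdot\frac{hM_j}Q=M_j/8$ pieces.
A piece that was added to a reserve graph is still there, or was moved to a certificate, or has died.
The number of such pieces is at most
\[
2Qt_j+4Qht_j+\frac{M_j}{512h^2}\le\frac{M_j}4 .
\]
So fewer than $M_{j+1}$ pieces are passed on, and the algorithm is never stopped.
At most $32hQ$ pieces get beyond all tiers, which bounds the number of explicit arcs.

Now consider a living piece from $a$ to $b$.
The current pieces inside it form a walk from $a$ to $b$ on at most $\sigma+2$ distinct terminals.
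This walk contains a path with at most $\sigma+1$ arcs.
So $(x_a-x_b)^2$ is at most $\sigma+1$ times the sum of the squared differences over these current pieces.
Conversely, a current piece lies inside at most $\sigma+1$ living pieces, because its proper ancestors were cut by distinct terminals.
Thus the squared differences over all living pieces sum to at most $2(\sigma+1)^2\cE_H(x)$.
A living backbone edge has at least $t_j/2$ certificate paths that consist of at most $h$ living pieces each.
Cauchy--Schwarz along these paths gives~\eqref{eq:backbone}.

An entry takes $O(t_j)$ searches and $O(ht_j)$ edge updates, and $t_j\le M/Q\le K$.
Cuts and deaths are detected from lists of the pieces through each vertex.
These lists have total size $MK$.
\end{proof}

\subsection{Sampling and Routing}\label{sec:sample}

Let $\delta$ be a power of $1/2$ with $1/n\le\delta\le1/\log^2n$, to be chosen later.
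\emph{Until it is chosen, the factors hidden by $\hO$ do not depend on $\delta$.}
We maintain a directed graph $H^\circ$ and an undirected \emph{support graph} $W$, whose edge weights $c_e$ we call capacities.
Each current piece and each arc of $H^\circ$ has a \emph{route}, which is a walk in $W$ with the same first and last vertex.
A loop has the empty route.

Each explicit arc belongs to $H^\circ$.
It has its own parallel edge in $W$, with capacity equal to its weight, and this edge is the route of the arc and of its pieces.
The living backbone edges of tier $j$ belong to $W$ with capacity $t_j$.
It remains to treat the placed pieces.
Fix a tier and write $t=t_j$.
Each of its placed pieces is \emph{held} by exactly one \emph{group}.

\paragraph{Building a group.}
A backbone edge is \emph{hot} for the group if more than $\delta t$ of the paths of its pieces use the edge.
Otherwise it is \emph{cold}.
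If the path of a piece has no hot edge, then the path is its route.
Otherwise the piece has a \emph{core arc} $(a',b')$, which leads from the start of the first hot edge on its path to the end of the last one.

Ignoring directions, partition the core arcs into \emph{clusters} by Theorem~\ref{thm:exp}.
In a cluster, let $d_a$ be the initial number of arcs incident to $a$, and let $\DD=\operatorname{diag}(d)$.
Add to $W$ a new \emph{center} $z$ and, for each vertex $a$ of the cluster, a \emph{spoke} $\{a,z\}$ of capacity $d_a$.
The route of a piece with core arc $(a',b')$ follows its path to $a'$, then goes $a'\to z\to b'$, and then follows its path again.
Routes have at most $h+1$ edges.

Sample each core arc $(a',b')$ independently with probability $p$, where $p$ is $\min\{1,s/\min(d_{a'},d_{b'})\}$ rounded up to a power of two and $s=\Theta(\delta^{-4}\log n)$.
A sampled arc joins $H^\circ$ with weight $1/p$ and route $a'\to z\to b'$.
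Let $\EE$ be the directed adjacency matrix of the sample minus that of the cluster.
The matrix and scalar Bernstein inequalities~\cite{Tro12} show that, with high probability, the sample has $O(s)$ arcs per vertex on average and
\begin{equation}\label{eq:sample}
\|\DD^{-1/2}\EE\DD^{-1/2}\|\le\delta^2,\qquad |(\EE\one)_a|,\ |(\EE^\top\one)_a|\le\delta^2d_a\quad\text{for all }a .
\end{equation}
Indeed, after normalization each random summand has norm at most $1/s$, and the variance is at most $1/s$.
We use nothing else about the sample, so it does not matter that the adversary sees it.

\paragraph{Removing pieces.}
When a piece stops being placed in the tier, we delete its core arc from every existing cluster that was built with it.
This does not change $\EE$ or the sample.
Each cluster keeps a growing set $Z$ of \emph{dropped} vertices, and $Y$ denotes its other vertices.
We repeatedly drop any $a\in Y$ such that
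\begin{enumerate}
\item $a$ has been pruned by Theorem~\ref{thm:exp}, or
\item more than $\delta d_a$ arcs incident to $a$ have been deleted, or
\item $|(\EE\one_Z)_a|>\delta d_a$ or $|(\EE^\top\one_Z)_a|>\delta d_a$.
\end{enumerate}
Dropping $a$ removes its spoke from $W$ and its sampled arcs from $H^\circ$.
The group \emph{releases} the pieces it holds whose core arcs in this cluster are incident to $a$.
Released pieces are still placed in the tier, so their core arcs are not deleted from the cluster.

\paragraph{Inserting pieces.}
At the end of each step we first process the removals.
We then divide the newly placed and the released pieces into batches of size $t$, with at most one smaller batch.
Each batch becomes a group of rank $0$.
Whenever two groups have the same rank, we discard both, with their spokes and samples, and build a group of the next rank from the pieces they hold~\cite{BS80}.
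A group of rank $r$ is built from at most $2^rt$ pieces, and $O(\log n)$ groups exist at a time.

\begin{lemma}[Recourse]\label{lem:count}
In total, $\hO(\delta^{-6}Q)$ edges and arcs are ever added to $W$ and $H^\circ$.
The pieces are given $\hO(M/\delta)$ routes in total.
For every $c\ge1$, at most $\hO(\delta^{-2}cQ)$ of these routes use an edge of capacity at most $c$.
\end{lemma}
\begin{proof}
Consider a cluster after $i$ deletions, and measure volume by $d$.
The vertices dropped by the first two rules have volume $O(i/\phi+i/\delta)$.
Let $Z_3$ be the set dropped by the third rule.
Order $Z$ by the time of dropping.
Every prefix of this order is a union of $O(\log n)$ dyadic intervals $I$.
By Cauchy--Schwarz and~\eqref{eq:sample},
\[
\delta^2\vol(Z_3)\le O(\log n)\sum_I\sum_a\frac{(\EE\one_I)_a^2+(\EE^\top\one_I)_a^2}{d_a}
\le O(\delta^4\log n)\sum_I\vol(I)=O(\delta^4\log^2n)\vol(Z).
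\]
So $\vol(Z_3)\le\vol(Z)/2$, and the cluster releases at most $\vol(Z)=\hO(i/\delta)$ pieces.

A piece stops being placed in the tier only once, and this causes $O(\log n)$ deletions.
Hence there are $\hO(M_j/\delta)=\hO(tQ/\delta)$ insertions, in $\hO(Q/\delta)$ batches.
Each insertion leads to $O(\log n)$ routes.
For each $r$ we build $\hO(Q/\delta)/2^r$ groups of rank $r$, and each of them has at most $2^rh/\delta$ hot edges.
This gives $\hO(\delta^{-2}Q)$ spokes and $\hO(\delta^{-6}Q)$ sampled arcs.

The tiers with $t_j\le c$ give out $\hO(cQ/\delta)$ routes.
A spoke, or the edge of an explicit arc, lies on the routes of at most as many pieces as its capacity.
Together with Lemma~\ref{lem:backbone}, this proves all three bounds.
\end{proof}

A \emph{flow} on $W$ is an antisymmetric function on its oriented edges, and we identify a walk with the unit flow along it.
For a flow $f$, define $\JJ_f$ by a sum over the edges, each in one arbitrary orientation:
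\[
x^\top\JJ_fy=\sum_{e=(a,b)}f_eJ_{ab},\qquad J_{ab}=\tfrac12(x_a+x_b)(y_a-y_b)=\ell_{ab}-\tfrac12(x_a-x_b)(y_a-y_b).
\]
From now on, $f$ is the sum of the routes of all current pieces minus the weighted sum of the routes of the arcs of $H^\circ$.
This is the flow that repairs the degrees of $H^\circ$.

\begin{lemma}[Accuracy]\label{lem:acc}
After each step:
\begin{enumerate}
\item $|f_e|\le\hO(\delta)c_e$ for every edge $e$ of $W$;
\item $|x^\top(\LL_{H^\circ}+\JJ_f-\LL_H)y|\le\hO(\sqrt\delta)\sqrt{\cE_W(x)\cE_W(y)}$ for all $x,y$;
\item every $x\in\mathbb R^T$ has an extension to the centers with $\cE_W(x)\le\hO(1)\,\cE_H(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a cluster, let $\EE'$ be the adjacency matrix of its arcs in $H^\circ$ minus that of the core arcs of the pieces it holds.
This is the restriction of $\EE$ to $Y\times Y$ plus the adjacency matrix of the deleted arcs inside $Y$.
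By the second rule, the latter matrix has row and column sums at most $\delta d_a$, so its normalized norm is at most $\delta$.
With~\eqref{eq:sample} and the third rule, we get
\begin{equation}\label{eq:current}
\|\DD^{-1/2}\EE'\DD^{-1/2}\|\le2\delta,\qquad|(\EE'\one)_a|,\ |(\EE'^\top\one)_a|\le3\delta d_a .
\end{equation}

(1) The flow on a spoke is the difference between a row sum and a column sum of $\EE'$.
The flow on the edge of an explicit arc is zero.
A route uses a backbone edge only if the edge is cold for its group.
So $O(\delta t\log n)$ routes use any one backbone edge of capacity $t$.

(2) For a piece or an arc from $a$ to $b$, call $\ell_{ab}-x^\top\JJ_{\mathrm{route}}\,y$ its \emph{defect}.
We must compare the total defect of the pieces with the weighted total defect of $H^\circ$.
Explicit arcs contribute equally to both.

Take a placed piece.
Apply~\eqref{eq:shortcut} to the walk formed by the backbone edges of its route and its core arc, if it has one.
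It shows that the defect of the piece equals the defect of its core arc, with route $a'\to z\to b'$, plus a remainder.
Every product in the remainder has a factor that is a difference across a backbone edge of the route.
So the absolute value of the remainder is at most
\[
O(h)\Big(\sqrt{C(x)B(y)}+\sqrt{B(x)C(y)}\Big),
\]
where $C$ is the sum of squared differences over the backbone edges of the route, and $B$ is the same sum over the whole path of the piece.
Summed over all pieces, $C$ is at most $O(\delta\log n)\cE_W$ and $B$ is at most $32h^2\cE_W$.
By Cauchy--Schwarz, the remainders are within the claimed bound.

In a cluster with center $z$, put $x'_a=x_a-x_z$ and $y'_a=y_a-y_z$ for $a\in Y$.
By~\eqref{eq:shortcut}, an arc $(a,b)$ routed through $z$ has defect $-x'_ay'_b+\frac12x'_ay'_a+\frac12x'_by'_b$.
So the sampled arcs and the core arcs differ in total defect by
\[
-x'^\top\EE'y'+\tfrac12\sum_{a\in Y}(\EE'\one+\EE'^\top\one)_a\,x'_ay'_a .
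\]
By~\eqref{eq:current} this has absolute value at most $5\delta\|x'\|_d\|y'\|_d$, and $\|x'\|_d^2$ is the energy of the spokes.
Summing over the clusters with Cauchy--Schwarz proves (2).

(3) The edges of explicit arcs have energy at most $2\cE_H(x)$, and the backbones are covered by~\eqref{eq:backbone}.
A vertex $a\in Y$ is not pruned and still has at least $d_a/2$ arcs.
By Theorem~\ref{thm:exp}, for a suitable $x_z$ the spokes of a cluster have energy at most $O(\phi^{-2})\sum(x_{a'}-x_{b'})^2$, summed over its undeleted core arcs.
Each such arc belongs to a placed piece, whose path is alive, and $(x_{a'}-x_{b'})^2\le hB(x)$.
A piece has core arcs in $O(\log n)$ existing clusters.
So the spokes have at most $\hO(1)$ times the energy of the backbones.
\end{proof}

\subsection{Postponing Short Cycles}\label{sec:lazy}

The graphs $H^\circ$ and $W$ change rarely, but $f$ changes with every new route.
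The next lemma lets us hide almost all of these changes.

\begin{lemma}[Lazy circulation]\label{lem:lazy}
Let $c,N\le\poly(n)$ be positive integers.
Consider an undirected multigraph to which edges may be added at any time, and an online sequence of at most $N$ \emph{events}.
An event either removes an edge, or supplies at most $c$ closed walks of length $O(h)$ in the current graph.
A deterministic algorithm maintains an integer flow $\psi$, on present and removed edges, with the following property.
After each event, the sum of all supplied walks minus $\psi$ is the sum of a multiset of closed walks in the current graph.
These walks have length $\hO(1)$, and together they traverse each edge $\hO(\delta c)$ times.
The entries of $\psi$ change $\hO(N/\delta)$ times in total, and the total time is $NcK/\delta$.
\end{lemma}
\begin{proof}
We call the walks of the multiset \emph{stored}, and we record multiplicities as weights.
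The \emph{load} of a set of weighted walks on an edge is the total weight of their traversals of it, in either direction.
Their \emph{mass} is the sum of all loads.

We first describe how to process a block of $s$ consecutive events.
Form a work list from the walks supplied in the block and the stored walks that use an edge removed in the block.
The latter are taken out of storage.
For $i=0,1,\dots,\lceil\log c\rceil+1$ do the following.
At the start of round $i$, all weights in the list are multiples of $2^i$.
\begin{enumerate}
\item Mark every edge that has been removed or on which the list has load more than $\delta c$.
Add the flow of the list on the marked edges to $\psi$, and delete these traversals from the walks.
This cuts the walks into shorter ones.
A closed walk is treated cyclically, so every nonclosed walk in the list has its ends at edges that have been marked.
\item Call a walk \emph{odd} if its weight is an odd multiple of $2^i$.
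View the odd walks as the edges of an undirected multigraph on their ends.
A closed odd walk is a cycle by itself.
Take the other odd walks one at a time, and search between the ends of each among the walks kept so far.
If the search succeeds, remove the resulting cycle of at most $h+1$ walks.
Otherwise keep the walk.
At the end, move the kept walks, with their full weights, from the list to $\psi$.
\item Orient each cycle so that its forward walks have total length at least that of its backward walks.
Subtract $2^i$ from the weights of the forward walks and add $2^i$ to the weights of the backward walks.
Store the closed walk around the cycle with weight $2^i$.
\end{enumerate}
Each of the three operations preserves the sum, as flows, of $\psi$, the list and the stored walks.
None of them increases the mass of the list, and after the third no walk is odd.
The first operation of the last round empties the list, since then $2^i>\delta c$.
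The walks stored in one round have load at most $\delta c$ on each edge and avoid the removed edges.
So one block increases the stored load by $O(\delta c\log n)$, and it multiplies the bound on the length of a walk by at most $h+1$.

Let $\xi=\lceil\log^{1/14}n\rceil$.
If the current state comes from at most $\xi$ blocks, then the stored walks have load $\hO(\delta c)$ and length $O(h)(h+1)^\xi=\hO(1)$.
Here we use $13/14<0.93$.
The list for a block of $s$ events then has mass $\hO(sc)$, so $\hO(s/\delta)$ edges are marked.
A walk is kept only after a failed search, so $\hO(s/\delta)$ walks are kept in each round.
Hence the block changes $\hO(s/\delta)$ entries of $\psi$ and takes time $scK/\delta$.

It remains to limit the number of blocks.
Let $b=\lceil(N+1)^{1/\xi}\rceil=\hO(1)$, and write the number of events so far as $\sum_{j<\xi}a_jb^j$ with digits $0\le a_j<b$.
We maintain the state obtained by processing consecutive blocks of sizes $a_{\xi-1}b^{\xi-1},\dots,a_0b^0$.
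After a new event, we undo the blocks whose digits have changed, using a log of their changes, and process the new ones.
Digit $j$ changes at most $N/b^j$ times, and its block has fewer than $b^{j+1}$ events.
The processed blocks thus have total size at most $\xi bN=\hO(N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:level}}

\begin{proof}
\emph{Changes of routes are sums of short cycles.}
Consider a step after the initialization.
Add a temporary vertex $o$, and join it to each terminal added in this step by a temporary edge of infinite capacity.
Take a piece from $a$ to $b$ that existed before the step and was not deleted, and let $\omega_0$ be its old route.
If it was not cut but has a new route $\omega_1$, the change is the closed walk $\omega_1-\omega_0$.
If it was cut, let $v_1,\dots,v_r$ be its successive visits to new terminals, and let $\omega_1,\dots,\omega_{r+1}$ be the routes of the new pieces at the end of the step.
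The change is then the sum of the closed walks
\[
o\to v_i\xrightarrow{\ \omega_{i+1}\ }v_{i+1}\to o\quad(1\le i<r),
\qquad
o\to v_r\xrightarrow{\ \omega_{r+1}\ }b\xrightarrow{\ -\omega_0\ }a\xrightarrow{\ \omega_1\ }v_1\to o .
\]
The temporary edges cancel in this sum.
We discard the closed walks in which all routes are empty, as they are zero flows.
Each closed walk has length $O(h)$, and each route appears in at most two of them over the whole execution.

\emph{A flow that rarely changes.}
Run one copy of Lemma~\ref{lem:lazy} for each $c=1,2,4,\dots,M/Q$.
Supply each closed walk to the copy with the largest $c$ that does not exceed the capacity of any of its edges.
In each step we first supply the walks, $c$ at a time.
We then remove the temporary edges and the edges that have left $W$.
By Lemma~\ref{lem:count}, copy $c$ receives $\hO(\delta^{-2}cQ)$ walks, so it has $N=\hO(\delta^{-6}Q)$ events.

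Let $g$ be the sum of the walks stored by all copies, and let $\tilde f=f-g$.
After each step, $\tilde f$ is a flow on the current graph $W$.
It equals the sum of the initial routes and all the flows $\psi$, minus the routes of the deleted pieces and the weighted routes of $H^\circ$.
The pieces deleted in one step share a route of one edge.
So the entries of $\tilde f$ change $\hO(\delta^{-7}Q)$ times in total, counting their initial values.

The walks stored by copy $c$ use only edges of capacity at least $c$.
Hence all stored walks together have load $\hO(\delta)c_e$ on each edge $e$.
Along a closed walk $\omega$ the differences of $y$ sum to zero, so $x^\top\JJ_\omega y$ does not change if we shift $x$ to vanish at a vertex of $\omega$.
Therefore
\[
|x^\top\JJ_\omega y|\le|\omega|\Big(\sum_{(a,b)\in\omega}(x_a-x_b)^2\Big)^{1/2}\Big(\sum_{(a,b)\in\omega}(y_a-y_b)^2\Big)^{1/2}.
\]
Summing over the stored walks gives $|x^\top\JJ_gy|\le\hO(\delta)\sqrt{\cE_W(x)\cE_W(y)}$.
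So Lemma~\ref{lem:acc} also holds with $\tilde f$ in place of $f$.
Let $\Gamma=\hO(1)$ be a power of two that bounds the three hidden factors in this version of the lemma.
It does not depend on $\delta$, so we may now set
\[
\rho=\lambda/\Gamma,\qquad\delta=\rho^4 .
\]
Then $1/\delta=\hO(1)$, $\Gamma\sqrt\delta=\lambda\rho$, and $|\tilde f_e|\le\rho c_e$.

\emph{The output.}
For each class, take $H^\circ$ and add, for each edge $e=(a,b)$ of $W$, the arc $(a,b)$ with weight $\rho c_e+\tilde f_e/2$ and the arc $(b,a)$ with weight $\rho c_e-\tilde f_e/2$.
These weights are positive, and the Laplacian of the result is $\LL_{H^\circ}+\rho\LL_W+\JJ_{\tilde f}$.
The graph $\widetilde H$ is the sum of these graphs, each scaled by the weight of its class, together with the inserted arcs.
The bounds on its weights are immediate.
It changes $\hO(Q)=\hO(m/k)$ times, which fixes $\gamma$.
By Lemmas~\ref{lem:backbone}, \ref{lem:count} and~\ref{lem:lazy} and Theorem~\ref{thm:walks}, the total time is $mK$.

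Let $G'$ be the current version of the subdivided graph $G$, and let $H^*=\cP[T]+G'-G$.
Let $W^*$ be the sum of the scaled support graphs of all classes.
Part (2) of Lemma~\ref{lem:acc} and Cauchy--Schwarz over the classes give
\[
\big|x^\top(\LL_{\widetilde H}-\LL_{H^*}-\rho\LL_{W^*})y\big|\le\lambda\rho\sqrt{\cE_{W^*}(x)\cE_{W^*}(y)} .
\]
Taking $x=\one$ shows that $\widetilde H$ is exactly Eulerian, because $H^*$ and $W^*$ are.
The inequality then gives $\LL_{\widetilde H}\approx_\lambda\LL_{H^*}+\rho\LL_{W^*}$.
The Schur complement of the right-hand side onto $T$ is $\LL_{H^*}+\rho\SC(W^*,T)$.
The second term is symmetric and positive semidefinite, and by part (3) of Lemma~\ref{lem:acc} its quadratic form is at most $\lambda\cE_{H^*}$.
With Lemma~\ref{lem:stable} and Theorem~\ref{thm:walks}, we obtain
\[
\SC(\widetilde H,T)\ \approx_{2\lambda}\ \LL_{H^*}+\rho\SC(W^*,T)\ \approx_\lambda\ \LL_{H^*}\ \approx_{\lambda\log n}\ \SC(G',T).
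\]
One more application of Lemma~\ref{lem:stable} passes from $T$ to $S\subseteq T$.

\emph{The adversary.}
Randomness is used for the requests and in three static routines: the walk system, the expander decompositions and the sampling.
Lemma~\ref{lem:load} uses only that each coin is fresh.
Each static routine runs with fresh random bits on an input determined by the past, and with high probability it establishes a property that holds for all possible future operations.
A union bound over the $\poly(n)$ calls completes the proof.
\end{proof}

\end{document}
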